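\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\M}{\operatorname{M}}
\newcommand{\q}{\operatorname{q}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Randomly punctured dimer systems]{Randomly punctured dimer systems, perfect screening of charges and a $(\log L)^{-3/2}$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting with the 1963 work of Fisher and Stephenson, a long series of results has shown that finitely many holes in a sea of dimers interact like electric charges. In this paper we give the holes a positive density: each vertex of the square lattice is removed independently with probability $p$, and what remains is packed with as many dimers as possible. We prove that for every $p>0$ the long range interaction disappears altogether. The system splits into finite pieces, which are packed independently and do not depend on the boundary conditions, and the correlation of two additional holes is exactly the product of their individual correlations once they are far enough apart. We also find the length at which this happens: its logarithm has order $p^{-2/3}$. Equivalently, the $L\times L$ torus breaks up when $p$ reaches order $(\log L)^{-3/2}$. In three or more dimensions we prove the opposite behavior: for small $p$ a single piece fills almost the whole torus, and it selects one of the two colors at random. This establishes the main features of ``Dulmage--Mendelsohn percolation,'' previously observed in simulations.
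\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with dimer coverings of lattices in which holes have been made. The study of such systems goes back to Fisher and Stephenson \cite{FS}, who considered two monomers in a sea of dimers on the square lattice.

Color the lattice in chessboard fashion, and let the {\it charge} $\q(O)$ of a set of vertices $O$ be the number of its white vertices minus the number of its black ones. Ciucu's electrostatic conjecture (see \cite{Cpnas,Ccol}) states that the correlation of distant holes $O_1,\dotsc,O_n$ obeys Coulomb's law,
\begin{equation}
\omega(O_1,\dotsc,O_n)\sim c\prod_{i<j}\operatorname{d}(O_i,O_j)^{\frac12\q(O_i)\q(O_j)}.
\label{coulomb}
\end{equation}
It was proved for collinear holes in \cite{Ccol}, and for monomers in general position by Dub\'edat \cite{Dub}. In \cite{Cwin}, Ciucu found exact formulas and an unexpected symmetry for holes shaped like odd Aztec rectangles, both in planar regions and on the torus.

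In \eqref{coulomb} the number of holes is fixed while the lattice grows. It is natural to ask what becomes of the electrostatic picture when the holes have a positive density, as vacancies in a crystal do. The simplest model is to remove each vertex independently with probability $p$. A large region then has no perfect matching, so one considers its maximum matchings.

Gauss's law suggests that the answer should depend on the dimension. The flux that dimers can carry out of a cube of side $r$ in $\Z^d$ is at most of order $r^{d-1}$, while the net charge of the holes inside it has order $\sqrt p\,r^{d/2}$. For $d\geq3$ the dimers win comfortably. For $d=2$ the two quantities grow at the same rate, and for small $p$ the dimers seem to win again.

The main result of this paper is that in the plane they lose, however small $p$ is. The lattice falls apart into finite pieces with no dimer running between them, and \eqref{coulomb} is replaced by an exact factorization. This is presented in Section 3 (see Theorem \ref{tfinite} and Corollary \ref{tscreen}). The pieces are those of the Dulmage--Mendelsohn decomposition, which is recalled in Section 2.

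In Section 4 we turn to the torus. We show that in two dimensions it breaks up when $p$ is of order $(\log L)^{-3/2}$, and that in higher dimensions it does not break up for small $p$ (see Theorems \ref{tplane} and \ref{tspace}).

These questions were studied numerically by Bhola, Biswas, Islam and Damle \cite{BBID}. They found that the regions carrying the monomers stay finite in two dimensions, with a size that diverges as $p\to0$, while in three dimensions they percolate and break the symmetry between the two colors. Our theorems prove these statements for independent holes. They also show that the divergence is faster than any power of $1/p$.

Our proofs are given in Sections 5--7. They rest on an analogy with the random field Ising model, and they borrow several ideas from its theory. The effect of weak disorder in two dimensions was predicted by Imry and Ma \cite{IM} and proved by Aizenman and Wehr \cite{AW}. The corresponding length scale was found by Ding and Wirth \cite{DW}, using the multiscale curves that Leighton and Shor \cite{LS} introduced for grid matchings; Section 5 adapts their idea. Section 7 combines the Peierls argument of Ding and Zhuang \cite{DZ} with Dobrushin's shift for the hard-core model \cite{Dob}. The closest rigorous result we know of is that of Ayuso Ventura, Chiarini, Helmuth and Powell \cite{ACHP}, who showed that weak disorder destroys the phase transition of the hard-core model on $\Z^2$. It can be viewed as a positive temperature counterpart of the fact that the bound in Theorem \ref{tinfl} tends to zero.

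\section{Three kinds of pieces}

Let $\Gamma$ be a finite bipartite graph. Denote by $\nu(\Gamma)$ the number of edges in a maximum matching of $\Gamma$, and by $\M(\Gamma)$ the number of maximum matchings. We call an edge {\it active} if it belongs to some maximum matching, and a vertex {\it loose} if some maximum matching leaves it uncovered.

The {\it pieces} of $\Gamma$ are the connected components of the graph formed by all its vertices and its active edges. Choosing a maximum matching of $\Gamma$ amounts to choosing one in each piece. Thus $\M(\Gamma)=\prod_P\M(P)$, and under the uniform measure the pieces are independent.

A set of vertices is {\it closed} if it contains all neighbors of its white vertices. It is {\it optimal} if it has maximum charge among closed sets. The following facts are due to K\H{o}nig and to Dulmage and Mendelsohn \cite{DM} (see \cite[Chapters 3 and 4]{LP}).

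\begin{theo}
\label{tdm}
$(${\rm a}$)$ No two loose vertices are adjacent. The components of the subgraph induced by the loose white vertices and their neighbors are pieces, and they have positive charge. We call them {\rm white pieces}, and define {\rm black pieces} analogously. Any other piece $P$ is {\rm neutral}: it is covered by every maximum matching, and $P-b-w$ has a perfect matching for every black $b\in P$ and white $w\in P$.

$(${\rm b}$)$ The union of the white pieces is the smallest optimal set, and the complement of the union of the black pieces is the largest. Given two distinct pieces that are not both white and not both black, some optimal set contains one of them and is disjoint from the other.

$(${\rm c}$)$ If $S$ is optimal, the white vertices in $S$ together with the black vertices outside $S$ form a maximum independent set.
\end{theo}

Let $\delta_v(\Gamma)$ be 1 if $v$ is loose in $\Gamma+v$, and 0 otherwise. Then
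\begin{equation}
\nu(\Gamma+v)-\nu(\Gamma-v)=1-\delta_v(\Gamma).
\label{eadd}
\end{equation}
For induced subgraphs $\Gamma$ and $\Gamma'$ of a common bipartite graph, write $\Gamma\leq\Gamma'$ if $\Gamma'$ is obtained from $\Gamma$ by adding white vertices and deleting black ones.

\begin{lem}
\label{tmono}
If $\Gamma\leq\Gamma'$, then $\delta_v(\Gamma)\leq\delta_v(\Gamma')$ for white $v$, and $\delta_v(\Gamma)\geq\delta_v(\Gamma')$ for black $v$.
\end{lem}

\begin{proof}
By symmetry we may assume that $v$ is white and belongs to both graphs. Among the closed sets of the ambient graph, let $S$ and $S'$ be the smallest ones maximizing $\q(\,\cdot\cap\Gamma)$ and $\q(\,\cdot\cap\Gamma')$. By Theorem \ref{tdm}(b), their white vertices are the loose white vertices of $\Gamma$ and of $\Gamma'$. Since $S\cup S'$ is closed,
$$
\q((S\setminus S')\cap\Gamma)\leq\q((S\setminus S')\cap\Gamma')\leq0 .
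$$
Thus the closed set $S\cap S'$ is also a maximizer for $\Gamma$, and so $S\subset S'$.
\end{proof}

\section{The square lattice with random holes}

Let $0<p<1$ and set $\kappa=p(1-p)$. Make each site of $\Z^d$ a hole with probability $p$, independently, and let $G$ be the graph induced by the remaining sites. Denote by $B_r(v)$ the cube of sites within $\ell^\infty$-distance $r$ of $v$, and set $B_r=B_r(0)$. For a set of sites $A$, let $\partial A$ be the set of lattice edges with exactly one endpoint in $A$.

By a {\it finite graph} we will mean a finite induced subgraph of $\Z^d$, or an induced subgraph of a large torus of even side. It {\it agrees with $G$ on $A$} if it has the same vertices as $G$ in $A$.

For a finite set $A$, let $G_A^+$ be obtained from $G\cap A$ by adding all white sites outside $A$ that are adjacent to $A$. Define $G_A^-$ similarly, using black sites. Any finite graph $\Gamma$ that agrees with $G$ on $A$ satisfies $G_A^-\leq\Gamma\leq G_A^+$, up to isolated vertices. By Lemma \ref{tmono}, for $v\in A$ the value $\delta_v(\Gamma)$ lies between $\delta_v(G_A^-)$ and $\delta_v(G_A^+)$. Therefore
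$$
I_v(A)=|\delta_v(G_A^+)-\delta_v(G_A^-)|
$$
records whether the looseness of $v$ can be influenced from outside $A$, and it decreases as $A$ grows. Set
$$
\theta(r)=\E\, I_v(B_r(v)),
$$
which by symmetry does not depend on $v$.

\begin{theo}
\label{tinfl}
For $d=2$ there is an absolute constant $C$ such that for all $0<p<1$ and $r\geq2$,
\begin{equation}
\theta(r)\leq \frac{C}{\kappa^{1/3}\sqrt{\log r}}.
\end{equation}
\end{theo}

Our main result describes the structure of the infinite system.

\begin{theo}
\label{tfinite}
Let $d=2$ and $0<p<1$. Almost surely, $G$ can be partitioned into \textnormal{finite} sets $P$ with the following property: for each $P$ there is a $\rho$ such that $P$ is a piece of every finite graph that agrees with $G$ on $B_\rho$.
\end{theo}

In particular, the uniform measure on maximum matchings has an infinite volume limit that does not depend on the boundary conditions. In this limit the finite sets $P$ are packed independently.

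Now make an additional finite hole $O$, and define its correlation by
\begin{equation}
\omega(O)=\lim_{r\to\infty}\frac{\M((G\cap B_r)\setminus O)}{\M(G\cap B_r)}.
\label{eomega}
\end{equation}

\begin{cor}[{\bf Perfect screening}]
\label{tscreen}
Let $d=2$ and $0<p<1$. Almost surely, for every finite set $O$ the ratio in \eqref{eomega} is eventually constant, and there is a $\rho$ such that
\begin{equation}
\omega(O\cup O')=\omega(O)\,\omega(O')
\end{equation}
for every finite set $O'$ disjoint from $B_\rho$.
\end{cor}

\medskip
\noindent{\it Remark $1$.} Nothing is assumed here about the shapes or the charges of $O$ and $O'$. For instance, the correlation of two distant odd Aztec windows or diagonal slits of \cite{Cwin} factors exactly.

\section{Toroidal lattices with random holes}

Let $\T=(\Z/L\Z)^d$, where $L\geq4$ is even, and set $N=L^d$. Make holes in $\T$ independently with probability $p$. Denote by $\Theta(L,p)$ the expected number of vertices in the largest piece of the resulting graph, divided by $N$. When there are no holes, the whole torus is a single piece.

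\begin{theo}
\label{tplane}
Let $d=2$. For every $\eps>0$ there are constants $c,C>0$ such that, for $0<p\leq\frac12$,
\begin{align}
\Theta(L,p)&\geq1-\eps&&\text{if }\ p\leq c\,(\log L)^{-3/2},
\label{elow}
\\[5pt]
\Theta(L,p)&\leq\tfrac12+\eps&&\text{if }\ p\geq C\,(\log L)^{-3/2}.
\label{ehigh}
\end{align}
For each fixed $p\in(0,1)$ we have $\Theta(L,p)\to0$ as $L\to\infty$.
\end{theo}

In higher dimensions the large piece survives, and all the monomers in it have one randomly chosen color.

\begin{theo}
\label{tspace}
Let $d\geq3$ and $\eps>0$. There is a $p_0>0$ such that for $0<p\leq p_0$ we have $\Theta(L,p)\geq1-\eps$ for all $L$. Moreover, for all large $L$, with probability at least $\frac12-\eps$ there is a white piece with at least $(1-\eps)N$ vertices, and the same holds for black pieces.
\end{theo}

As a consequence, the length scale given by Theorem \ref{tinfl} is the correct one, and Theorem \ref{tfinite} fails in higher dimensions.

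\begin{cor}
\label{tsharp}
For every $d\geq2$ and $\eps>0$ there are $c,p_0>0$ such that the following holds for $0<p\leq p_0$. If $d=2$, then $\theta(r)\geq1-\eps$ whenever $\log r\leq c\,p^{-2/3}$. If $d\geq3$, then $\theta(r)\geq1-\eps$ for all $r$.
\end{cor}

\medskip
\noindent{\it Remark $2$.} The threshold in Theorem \ref{tplane} is not the one for the existence of a perfect matching. A vertex whose four neighbors are holes appears as soon as $p\gg L^{-1/2}$. At the threshold there are $L^{2-o(1)}$ small pieces, and they absorb part of the charge of the holes. This is why it does not suffice to combine Hall's theorem with an estimate for the charge enclosed by a curve.

\section{Proof of Theorem \ref{tinfl}}

Let $c_v$ be the contribution of the site $v$ to the charge of $G$. It is $0$ if $v$ is a hole, and otherwise it is $1$ for white $v$ and $-1$ for black $v$. The $c_v$'s are independent, each takes two consecutive values, and each has variance $\kappa$. For a function $F$ of them, let $\partial_vF$ be its increment when $c_v$ is raised from the lower value to the upper one.

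For a finite set $A$ define $X_A=\nu(G_A^-)-\nu(G_A^+)$. It depends only on the holes in $A$. Both terms lie between $\nu(G\cap A)$ and $\nu(G\cap A)+|\partial A|$. Together with \eqref{eadd} and Lemma \ref{tmono}, this gives
\begin{equation}
|X_A|\leq|\partial A|,\qquad\qquad \partial_vX_A=I_v(A)\quad\text{for }v\in A.
\label{eX}
\end{equation}
We will construct a random set $A$ whose boundary bends around the fluctuations of the charge at $k$ different scales. If $\theta$ is not small, $X_A$ will be too large for the first inequality in \eqref{eX} to hold.

Set $\ell=10^{2k}$, $s=k^{-1/2}$ and $\theta=\theta(2\ell)$. As $\theta(r)$ is non-increasing, it is enough to prove that
\begin{equation}
\theta^{3/2}\kappa^{1/2}k^{3/4}\leq C .
\label{egoal}
\end{equation}
We may assume that $\theta>0$, that $k$ exceeds a large absolute constant, and that $\kappa\geq k^{-3/2}$.

\medskip
\noindent{\it The curve.} For $j=0,\dotsc,k-1$, divide $[0,\ell]$ into intervals of length $\ell_j=10^{-j}\ell$, called the intervals of generation $j$. List all the intervals as $J_1,\dotsc,J_n$, in order of generation. Let $\phi_i(x)$ be the distance from $x$ to the complement of $J_i$. Given signs $\sigma_1,\dotsc,\sigma_n$, set
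$$
f=s\sum_{i=1}^n\sigma_i\phi_i,\qquad A=\{(x,y)\in\Z^2:0\leq x<\ell,\ -\ell\leq y\leq f(x)\},
$$
and let $f_j$ be the part of the sum coming from the generations before $j$. Note that $|f_j|,|f|\leq\frac59s\ell$, so that $A\subset B_{2\ell}(v)$ for every $v\in A$.

Suppose $J_i$ has generation $j$. Its {\it core} $T_i$ consists of the sites $(x,y)$ with $x$ in the middle third of $J_i$ and $|y-f_j(x)|\leq s\ell_j/10$, except that we drop the top site of any column containing an odd number of them. The core has equally many black and white sites, $|T_i|\geq c\,s\ell_j^2$, and its location is determined by $\sigma_1,\dotsc,\sigma_{i-1}$.

On the middle third of $J_i$ the term $s\sigma_i\phi_i$ moves the curve by at least $s\ell_j/3$. All later generations together move it by at most $s\ell_j/18$, and their cores extend at most $s\ell_j/100$ further. Therefore, whatever the later signs are:

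\smallskip
$(i)$ $T_i\subset A$ if $\sigma_i=1$, and $T_i\cap A=\emptyset$ if $\sigma_i=-1$;

$(ii)$ $T_i$ is disjoint from all later cores.

\medskip
\noindent{\it The signs.} Let $Z_i=\sum_{v\in T_i}c_v$. For a given location of the core, $Z_i$ is symmetric about 0 and has variance $\tau_i^2=\kappa|T_i|\geq1$. Set
$$
K_i=1+\tau_i\sqrt{2/\theta},\qquad Y_i=\frac12+\frac12\max\left(-1,\min\left(1,\frac{Z_i}{K_i}\right)\right).
$$
Let $U_1,\dotsc,U_n$ be independent uniform variables on $[0,1]$, independent of the holes. We say that $\sigma_i$ is chosen {\it greedily} if it equals 1 precisely when $U_i\leq Y_i$, and {\it blindly} if it equals 1 precisely when $U_i\leq\frac12$.

Let $\E_i$ denote expectation when $\sigma_1,\dotsc,\sigma_i$ are chosen blindly and the remaining signs greedily. By $(ii)$, each greedy choice examines sites that were not examined before, and $Y_i$ has mean $\frac12$. Hence under every $\E_i$ the signs are independent and unbiased. It follows that $\E_i|f(x+1)-f(x)|\leq s\sqrt k=1$, so by \eqref{eX}
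\begin{equation}
|\E_iX_A|\leq C\ell .
\label{eupper}
\end{equation}

\medskip
\noindent{\it The gain from one core.} We claim that
\begin{equation}
\E_{i-1}X_A-\E_iX_A\geq c\,\theta^{3/2}\sqrt{\kappa s}\;\ell_j,
\label{egain}
\end{equation}
where $j$ is the generation of $J_i$. On both sides $\sigma_1,\dotsc,\sigma_{i-1}$ are chosen blindly. Condition on them. This fixes $T_i$, and it does not change the distribution of the holes.

Let $A^\pm$ be the sets obtained by taking $\sigma_i=\pm1$ and continuing greedily. By $(ii)$, they are determined by $U_{i+1},\dotsc,U_n$ and the holes outside $T_i$. By $(i)$, $X_{A^-}$ does not depend on the holes in $T_i$. Therefore the left hand side of \eqref{egain} equals
$$
\E\left[(Y_i-\tfrac12)(X_{A^+}-X_{A^-})\right]=\E\,\Cov_{T_i}(Y_i,X_{A^+}),
$$
where $\Cov_{T_i}$ is the covariance with respect to the variables $c_v$, $v\in T_i$, alone.

Order the sites of $T_i$ and reveal them one at a time. The martingale increments of a function $F$ are $(c_v-\E c_v)\,\E[\partial_vF\mid c_u,\ u<v]$. Hence
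\begin{equation}
\E\,\Cov_{T_i}(Y_i,X_{A^+})=\kappa\sum_{v\in T_i}\E\left[\partial_vY_i(c)\;\partial_vX_{A^+}(c^v)\right],
\label{ecov}
\end{equation}
where $c^v$ is obtained from $c$ by resampling the sites $u\geq v$ of $T_i$.

Both factors in \eqref{ecov} are non-negative. The first equals $1/(2K_i)$ when $|Z_i|\leq K_i-1$, and by Chebyshev's inequality this fails with probability at most $\theta/2$. The second is at least $I_v(B_{2\ell}(v))$ evaluated at $c^v$, which equals 1 with probability $\theta$. So \eqref{ecov} is at least $\tau_i^2\theta/(4K_i)\geq c\,\theta^{3/2}\tau_i$, which proves \eqref{egain}.

Now sum \eqref{egain} over $i$. There are $\ell/\ell_j$ intervals of generation $j$, so \eqref{eupper} gives
$$
c\,\theta^{3/2}\sqrt{\kappa s}\;k\ell\leq \E_0X_A-\E_nX_A\leq C\ell .
$$
Since $s=k^{-1/2}$, this is \eqref{egoal}.
$\hfill\square$

\section{Proof of Theorem \ref{tfinite} and Corollary \ref{tscreen}}

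Call a quantity attached to finite graphs {\it stable} if, for some $\rho$, it takes the same value on all finite graphs $\Gamma$ that agree with $G$ on $B_\rho$.

The variable $I_v(B_r(v))\in\{0,1\}$ is non-increasing in $r$, so by Theorem \ref{tinfl} it is almost surely zero for large $r$. Thus every $\delta_v(\Gamma)$ is stable. We call a vertex of $G$ loose if its stable value is 1.

We will use repeatedly that an almost sure property of $G$ also holds almost surely for $G\setminus O$, for all finite sets $O$ at once. Indeed, the law of $G\setminus O$ is absolutely continuous with respect to that of $G$.

We also need the following theorem of Gandolfi, Keane and Russo \cite{GKR}. In it, a $*$-cluster is a connected component when diagonal steps are allowed.

\begin{theo}
\label{tgkr}
Consider a positively associated site percolation on $\Z^2$ that is invariant under translations and under the reflections in the coordinate axes, and ergodic under horizontal and under vertical translations. If the probability that the origin lies in an infinite occupied cluster is strictly between $0$ and $1$, then almost surely all vacant $*$-clusters are finite.
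\end{theo}

\noindent{\it Proof of Theorem $\ref{tfinite}$.} Call a component of the subgraph of $G$ induced by the loose white vertices and their neighbors a {\it white component}, and define black components analogously. We first show that all of these are finite.

The white sites form a square lattice rotated by $45^\circ$, whose faces are centered at the black sites. Declare a white site vacant if it is a loose vertex of $G$, and occupied otherwise. By Lemma \ref{tmono}, being vacant is an increasing function of the independent variables $c_v$, so this percolation is positively associated by Harris' inequality. It has the required symmetries, and it is mixing because it is a factor of an independent field. A site is vacant with positive probability, since it may be an isolated vertex.

Suppose that there is an infinite black component with positive probability, and hence almost surely. The four white sites around a loose black vertex are occupied, by Theorem \ref{tdm}(a), and they bound a face of the white lattice. Two such faces share a corner if their centers have a common neighbor. Thus there is an infinite occupied cluster, and by Theorem \ref{tgkr} all vacant $*$-clusters are finite.

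On the other hand, two white vertices with a common neighbor lie on a common face, so the white vertices of a white component belong to a single vacant $*$-cluster. Therefore all white components are finite. This is a contradiction, because translation by one unit interchanges the two colors and preserves the law of $G$. So all black components are finite, and by symmetry so are all white ones.

A finite component is determined by finitely many stable values $\delta_v$. By Theorem \ref{tdm}(a), the piece of $\Gamma$ containing any of its vertices is stable and equal to it.

Now let $v$ be a vertex of $G$ in no such component; say $v$ is black. If $\Gamma$ agrees with $G$ on a large enough cube, the piece $P$ of $\Gamma$ containing $v$ is neutral. By Theorem \ref{tdm}(a), every white vertex of $P$ is loose in $\Gamma-v$. Hence $P-v$ is contained in the white pieces of $\Gamma-v$ that contain a neighbor of $v$. Applying the previous paragraphs to $G-v$, we see that these pieces are stable and finite. So $P$ lies in a finite set that does not depend on $\Gamma$.

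Finally, an edge $bw$ is active if and only if $\nu(\Gamma)-\nu(\Gamma-b-w)=1$. By \eqref{eadd} this difference equals $2-\delta_b(\Gamma)-\delta_w(\Gamma-b)$, which is stable. Therefore $P$ is stable.
$\hfill\square$

\medskip
\noindent{\it Proof of Corollary $\ref{tscreen}$.} We first show that $\M(\Gamma-v)/\M(\Gamma)$ is stable for every vertex $v$.

Let $\mu$ and $\mu'$ be maximum matchings of $\Gamma$ and $\Gamma-v$. A component of $\mu\triangle\mu'$ that avoids $v$ has even length, since otherwise it would augment $\mu$ or $\mu'$. Switching along it shows that its edges are active in both graphs.

There is at most one other component, a path starting at $v$. If its length is even, switching $\mu$ along it shows that it lies in the piece of $\Gamma$ containing $v$. If its length is odd, remove its first edge and switch $\mu'$ along the rest. This shows that the rest lies in a piece of $\Gamma-v$ containing a neighbor of $v$.

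Let $U$ be the union of the pieces of $\Gamma$ and of $\Gamma-v$ that contain $v$ or one of its neighbors. We have shown that an edge which is active in just one of the two graphs has both ends in $U$. So the pieces disjoint from $U$ are the same for the two graphs, and they cancel in the ratio. By Theorem \ref{tfinite}, applied to $G$ and $G-v$, the set $U$ and the pieces that meet it are stable and finite. Thus the ratio is stable.

Deleting the vertices of $O$ one at a time, we obtain that $\M(\Gamma\setminus O)/\M(\Gamma)$ is stable. That is, it equals a constant $\omega(O)$ whenever $\Gamma$ agrees with $G$ on some $B_\rho$. If $O'$ is disjoint from $B_\rho$, take $\Gamma=(G\cap B_r)\setminus O'$ and let $r\to\infty$. This gives $\omega(O\cup O')/\omega(O')=\omega(O)$.
$\hfill\square$

\section{Proof of Theorems \ref{tplane} and \ref{tspace}}

In this section $\Gamma$ is the torus $\T$ with its random holes removed, and $W$ is the number of its loose white vertices. Constants may depend on $d$. We begin by ruling out large neutral pieces.

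\begin{lem}
\label{tneutral}
The probability that $\Gamma$ has a neutral piece with at least $N/2$ vertices is at most $16(\kappa N)^{-1/2}$.
\end{lem}

\begin{proof}
By Lemma \ref{tmono}, $W$ is increasing in the $c_v$'s. By the Cauchy--Schwarz inequality,
$$
\kappa\sum_v\E\,\partial_vW=\Cov\Big(W,\sum_vc_v\Big)\leq N\sqrt{\kappa N}.
$$
If there is such a piece, deleting any one of its black vertices makes all its white vertices loose. In that case $\sum_v\partial_vW\geq(N/4)^2$.
\end{proof}

\noindent{\it Proof of \eqref{ehigh} and of the last statement of Theorem $\ref{tplane}$.} All sites have the same probability of being a loose vertex, and two adjacent sites cannot both be loose. Hence $\E W\leq N/4$.

Let $r=\lfloor\sqrt L\rfloor$, and let $W^\pm$ be the number of white vertices $v$ of $\Gamma$ that are loose in $G^\pm_{B_r(v)}$. For large $L$ we have
\begin{equation}
W^-\leq W\leq W^+,\qquad \E(W^+-W^-)=(1-p)\,\theta(r)\frac N2,\qquad \operatorname{Var}W^\pm\leq Cr^dN,
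\label{elocal}
\end{equation}
the last because $W^\pm$ is a sum of indicators with range of dependence $2r$. For $d=2$ it follows that
$$
\E\,(2W-N/2)_+\leq N\left(\theta(r)+CL^{-1/2}\right).
$$
The white pieces have at most $2W$ vertices in total, and the same argument applies to the black ones. Together with Lemma \ref{tneutral}, this gives
$$
\Theta(L,p)\leq\tfrac12+2\theta(r)+CL^{-1/2}+16(\kappa N)^{-1/2}.
$$
Now \eqref{ehigh} follows from Theorem \ref{tinfl}.

For fixed $p$, Theorem \ref{tfinite} shows that the size of the piece containing a given vertex is tight as $L\to\infty$. Hence $\Theta(L,p)\to0$.
$\hfill\square$

\medskip
For the lower bounds we study the sets that separate pieces from one another. Let $\mathcal B$ be the family of nonempty sets $A\subset\T$ such that $|A|\leq N/2$ and both $A$ and $\T\setminus A$ are connected. We call $A\in\mathcal B$ an {\it enclosure} if there is a maximum independent set $J$ of $\Gamma$ such that the edges of $\Gamma$ in $\partial A$ have no endpoint in $J$, and their endpoints in $A$ all have the same color.

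\begin{lem}
\label{tsep}
The vertices of $\Gamma$ that lie in no enclosure all belong to the same piece.
\end{lem}

\begin{proof}
Let $u$ and $v$ lie in different pieces. By Theorem \ref{tdm}(b), there is an optimal set $S$ and a component $D$ of $S$ or of $\Gamma\setminus S$ that contains exactly one of them, say $u$. An edge of $\Gamma$ leaving $D$ joins a black vertex in $S$ to a white vertex outside $S$. Neither endpoint is in the independent set of Theorem \ref{tdm}(c).

Let $A$ be the component of $\T\setminus D$ containing $v$. Its complement is connected, and every edge of $\partial A$ has an endpoint in $D$. So the smaller of $A$ and $\T\setminus A$ is an enclosure, and it contains $u$ or $v$.
\end{proof}

Let $e$ be a coordinate unit vector. Split $A$ into maximal runs of consecutive sites in the direction $e$. Move the holes in each run by $e$, cyclically, so that the first site of the run takes the state of the last one. Denote the resulting graph by $\Gamma^{A,e}$; it has the same law as $\Gamma$. Let $\alpha$ denote the independence number, and let $m(A)$ be the number of edges in $\partial A$ that have a hole of $\Gamma$ as an endpoint.

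\begin{lem}
\label{tshift}
If $A$ is an enclosure, then for some $e$ we have
\begin{equation}
\alpha(\Gamma^{A,e})\geq\alpha(\Gamma)+\frac{|\partial A|}{2d}-2m(A).
\end{equation}
\end{lem}

\begin{proof}
Choose $e$ parallel to at least $|\partial A|/d$ edges of $\partial A$. After removing at most $m(A)$ vertices from $J$, no edge of $\partial A$ has an endpoint in $J$. Translate $J\cap A$ by $e$. It stays inside $A$, and together with $J\setminus A$ it forms an independent set of $\Gamma^{A,e}$.

At least $|\partial A|/(2d)-m(A)$ runs are bounded at both ends by edges of $\Gamma$. Add to the independent set the first site $v$ of each of them. These sites are vertices of $\Gamma^{A,e}$, they all have the same color, and they are not adjacent to $J\setminus A$. If $v$ were adjacent to $x+e$ with $x\in J\cap A$, then $x$ would be adjacent to $v-e\notin A$, which is impossible. So the enlarged set is independent.
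\end{proof}

To show that such a gain is unlikely, we use generic chaining. Let $\gamma_1$ and $\gamma_2$ be Talagrand's functionals of a finite metric space $(T,\varrho)$. We need the following facts from \cite[Chapter 2]{Tal}.

\smallskip
$(i)$ $\gamma_1(T,\varrho)\leq C\operatorname{diam}(T)\log|T|$.

$(ii)$ $\gamma_2(T,\varrho)\leq C\int_0^\infty\sqrt{\log\mathcal N(t)}\,dt$, where $\mathcal N(t)$ is the number of balls of radius $t$ needed to cover $T$.

$(iii)$ If $\varrho$ is the canonical metric of a centered Gaussian process, then $\gamma_2(T,\varrho)$ is at most a constant times the expected supremum of the process.

\smallskip
\noindent We also use the following tail bound (see \cite[Theorem 3.5]{Dir}). Suppose that
$$
\PP\left(|\xi_s-\xi_t|\geq\sqrt u\,\varrho_2(s,t)+u\,\varrho_1(s,t)\right)\leq2e^{-u}
$$
for all $s\neq t$ and $u\geq0$. Then for $t_0\in T$ and $u\geq1$, with probability at least $1-e^{-u}$,
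\begin{equation}
\sup_t|\xi_t-\xi_{t_0}|\leq C\left(\gamma_2(T,\varrho_2)+\gamma_1(T,\varrho_1)+\sqrt u\operatorname{diam}_{\varrho_2}T+u\operatorname{diam}_{\varrho_1}T\right).
\label{echain}
\end{equation}

For $\ell=2,4,8,\dotsc$, let $\mathcal B_\ell$ consist of the empty set and the sets $A\in\mathcal B$ with $0\in A$ and $\ell\leq|\partial A|<2\ell$. Equip it with the metric $\varrho(A,A')=|A\triangle A'|^{1/2}$. Set
$$
\Lambda=(\log L)^{3/4}\ \text{ if }d=2,\qquad\qquad\Lambda=1\ \text{ if }d\geq3 .
$$

\begin{lem}
\label{tgeom}
We have $|A|\leq C\ell^{d/(d-1)}$ for all $A\in\mathcal B_\ell$. Moreover, $|\mathcal B_\ell|\leq e^{C\ell}$ and $\gamma_2(\mathcal B_\ell,\varrho)\leq C\ell\Lambda$.
\end{lem}

\begin{proof}
The first claim is the isoperimetric inequality on the torus.

Group the edges of $\partial A$ into components, joining two edges when they lie on a common unit square. Each unit square contains an even number of edges of each component. A component with fewer than $L/8$ edges lies in a box with at most $L/2$ sites per side. The cycles of $\T$ are generated by the unit squares and by $d$ straight loops avoiding this box, so such a component is a cut. Since $\partial A$ is a minimal cut, the component is all of $\partial A$, and $A$ lies in the box.

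If there is no such component, then $\ell>L/16$ and there are at most $16\ell/L$ components. In either case, joining the components to the origin shows that $\partial A$ is contained in a connected set of at most $C\ell$ edges that touches the origin. This gives $|\mathcal B_\ell|\leq e^{C\ell}$.

Let $d=2$, and regard $A$ as a subset of the $L\times L$ square centered at the origin. In both cases above, its boundary in $\Z^2$ has at most $C\ell$ edges. Let $g_v$ be independent standard Gaussians. The Gaussian form of the Leighton--Shor theorem (see \cite{DW}, and also \cite{LS,Tal}) states that
$$
\E\max_{A'}\frac{1}{|\partial A'|}\sum_{v\in A'}g_v\leq C(\log L)^{3/4},
$$
the maximum being over the connected subsets of the square. Splitting $A$ into its components, we get $\E\sup_{A\in\mathcal B_\ell}\sum_{v\in A}g_v\leq C\ell\Lambda$, and $(iii)$ applies.

For $d\geq3$ we use the coarse graining of Fisher, Fr\"ohlich and Spencer \cite{FFS}. Let $r\leq\min(L,\ell^{1/(d-1)})$ be a power of 2. Partition $\T$ into a grid of boxes with sides in $[r,2r)$, and let $A_r$ be the union of the boxes at least half filled by $A$. The isoperimetric inequality in a box gives $|A\triangle A_r|\leq Cr\ell$. It also shows that two adjacent boxes, exactly one of which is in $A_r$, contain at least $cr^{d-1}$ edges of $\partial A$. So there are at most $n=C\ell r^{1-d}$ such pairs.

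A walk of length $C\ell$ from the origin visits all these pairs. Therefore they can be specified by at most $n$ displacement vectors of total length $C\ell$, together with one of boundedly many labels for each. It follows that there are at most $\exp(Cn\log2r)$ possibilities for $A_r$, so that
$$
\log\mathcal N(C\sqrt{r\ell})\leq C\ell\, r^{1-d}\log2r .
$$
For the largest $r$, the diameter of $\mathcal B_\ell$ is at most $C\sqrt{r\ell}$. For radii below $C\sqrt\ell$ we use $|\mathcal B_\ell|\leq e^{C\ell}$. Then $(ii)$ gives
$\gamma_2\leq C\ell\sum_rr^{1-d/2}\sqrt{\log2r}\leq C\ell$.
\end{proof}

\begin{lem}
\label{tpeierls}
For every $\eps>0$ there is a $c>0$ such that if $p\Lambda^2\leq c$, then the probability that the origin lies in an enclosure is at most $\eps$.
\end{lem}

\begin{proof}
Fix $e$ and set $\xi_A=\alpha(\Gamma^{A,e})$, so that $\xi_\emptyset=\alpha(\Gamma)$. The graphs $\Gamma^{A,e}$ and $\Gamma^{A',e}$ arise from $\Gamma$ by two permutations of the sites. These can differ at $v$ only if $v$ or $v-e$ is in $A\triangle A'$, or if $v$ begins runs of $A$ and of $A'$ that have different ends. So they differ on at most $3|A\triangle A'|$ sites.

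Condition on the states that the two permutations place identically. Then $\xi_A$ and $\xi_{A'}$ have the same conditional law, and changing one of the remaining states changes $\xi_A-\xi_{A'}$ by at most 1. Hence $\xi_A-\xi_{A'}$ is a sum of at most $3|A\triangle A'|$ martingale increments $a(\eta-p)$, where $|a|\leq1$ is predictable and $\eta$ is the indicator of a hole.

Let $\beta\geq1$. For $|\lambda|\leq\beta$ we have
$$
\log\E\, e^{\lambda a(\eta-p)}\leq p\,(e^{\lambda a}-1-\lambda a)\leq pe^\beta\lambda^2/2 .
$$
Chernoff's bound then shows that the hypothesis of \eqref{echain} holds with $\varrho_2=\sqrt{6pe^\beta}\,\varrho$, and with $\varrho_1$ equal to $2/\beta$ on distinct sets.

Apply \eqref{echain} with $u=K\log\ell$, where $K\geq2$. By Lemma \ref{tgeom}, $\sqrt{\log\ell}\,\operatorname{diam}_\varrho\mathcal B_\ell\leq C\ell\Lambda$. We obtain that, with probability at least $1-\ell^{-K}$,
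\begin{equation}
\sup_{A\in\mathcal B_\ell}\left(\alpha(\Gamma^{A,e})-\alpha(\Gamma)\right)\leq C\ell\left(\frac K\beta+\Lambda\sqrt{Kpe^\beta}\right).
\label{esup}
\end{equation}
Choose $K$ so that $d\sum_\ell\ell^{-K}\leq\eps/2$. Then choose $\beta$ large and $c$ small, so that the right hand side of \eqref{esup} is less than $\ell/(4d)$.

If $m(A)\geq\ell/(8d)$, then at least $\ell/(16d^2)$ of the at most $4\ell$ endpoints of the edges in $\partial A$ are holes. The probability that this happens for some $\ell$ and some $A\in\mathcal B_\ell$ is at most
$$
\sum_\ell e^{C\ell}\,2^{4\ell}\,p^{\ell/(16d^2)},
$$
which is at most $\eps/2$ if $c$ is small.

Outside these exceptional events, Lemma \ref{tshift} shows that no nonempty set in any $\mathcal B_\ell$ is an enclosure.
\end{proof}

\noindent{\it Proof of \eqref{elow} and of Theorem $\ref{tspace}$.} By symmetry, Lemma \ref{tpeierls} applies to every site. Together with Lemma \ref{tsep}, it gives $\Theta(L,p)\geq1-p-\eps$ whenever $p\Lambda^2\leq c(\eps)$. As $\eps$ is arbitrary and $\Lambda\geq1$, this proves \eqref{elow} and the first statement of Theorem \ref{tspace}.

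Now let $\eps<\frac12$, and take $p\Lambda^2$ so small that $\Theta(L,p)\geq1-\eps^2$. By Markov's inequality, with probability at least $1-\eps$ there is a piece with at least $(1-\eps)N$ vertices. If $\kappa N$ is large, Lemma \ref{tneutral} shows that it is neutral with probability at most $\eps$. By symmetry it is as likely to be white as black, so each color has probability at least $\frac12-\eps$.
$\hfill\square$

\medskip
\noindent{\it Proof of Corollary $\ref{tsharp}$.} The previous paragraph applies for small $p$, with $L$ arbitrarily large if $d\geq3$, and with $\log L$ a small multiple of $p^{-2/3}$ if $d=2$. We may assume that $\eps<\frac16$.

A white piece of that size contains at least $(1-\eps)N/2$ loose white vertices, and a black one leaves room for at most $\eps N$ of them. So each of the events $W\geq(1-\eps)N/2$ and $W\leq\eps N$ has probability at least $\frac13$. By \eqref{elocal} and Chebyshev's inequality, for large $L$ we get $\E W^+\geq(1-2\eps)N/2$ and $\E W^-\leq3\eps N/2$. Hence $\theta(\lfloor\sqrt L\rfloor)\geq1-5\eps$. Since $\theta$ is non-increasing and $\eps$ is arbitrary, the statement follows.
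$\hfill\square$

\section{Concluding remarks}

We have shown that the electrostatics of holes on the square lattice does not survive a positive density of random holes. The dimer system splits into finite independent pieces (Theorem \ref{tfinite}), and the interaction of additional holes vanishes exactly beyond a finite distance (Corollary \ref{tscreen}). The boundary stops being felt at a length whose logarithm has order $p^{-2/3}$ (Theorem \ref{tinfl} and Corollary \ref{tsharp}). In three or more dimensions a small density of holes leaves the system in essentially one piece (Theorem \ref{tspace}).

Our results leave several questions open. We expect that $\theta(r)$ and the tail of the size of a piece decay exponentially for each fixed $p$, and that $\frac12+\eps$ can be replaced by $\eps$ in \eqref{ehigh}. We have not proved either statement, nor that the threshold in Theorem \ref{tplane} has a sharp constant.

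It would also be interesting to know how much of Coulomb's law remains inside the large piece, at distances between the typical spacing $p^{-1/2}$ of the holes and the length at which the system breaks up.

\end{document}
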